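\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\tq}{\tilde q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[Determination of the potential by a single spectrum]{Determination of the Schr\"odinger potential by a single incomplete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

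\begin{document}

\begin{abstract}
We study the recovery of the potential of a Schr\"odinger operator from its eigenvalues alone, on a bounded domain of dimension at least two. On a generic $\cC^k$ domain, $2\le k<\infty$, any two sufficiently smooth potentials whose Dirichlet eigenvalues agree from some index on are shown to be equal. On any given smooth domain, the same holds for the Robin eigenvalues with a generic positive $\cC^k$ coefficient. For a dense set of domains, or of Robin coefficients, the recovery is H\"older stable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Om\subset\R^d$, $d\ge2$, be a bounded domain with $\cC^\infty$ boundary $\Ga$ and outward unit normal $\nu$. We are interested in the operator
$$-\Delta+q,$$
where $q$ is real valued. It acts either on a deformation of $\Om$ with the Dirichlet condition, or on $\Om$ itself with a Robin condition.

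On an interval, Borg's theorem recovers $q$ from two spectra. Its known counterparts for general potentials on domains of $\R^d$ require boundary traces of the eigenfunctions, or else infinitely many spectra. To our knowledge, it has remained open whether finitely many spectra can suffice. We prove that, generically, one does.

\subsection{The two eigenvalue problems}

Fix $s_0>0$ such that $(\sigma,s)\mapsto\sigma-s\nu(\sigma)$ is a diffeomorphism from $\Ga\times(-3s_0,3s_0)$ onto $\{\dist(\cdot,\Ga)<3s_0\}$. A real function $f\in\cC^2(\Ga)$ will play one of two roles.

\begin{itemize}
\item[(D)] We call $f$ admissible if $|f|\le2s_0$. We impose the Dirichlet condition on the boundary $\Ga_f$ of
\begin{align*}
\Om_f:={}&\{x\in\Om:\ \dist(x,\Ga)>2s_0\}\\
&\cup\{\sigma-s\nu(\sigma):\ \sigma\in\Ga,\ f(\sigma)<s<3s_0\}.
\end{align*}
We put $\cF^k:=\{f\in\cC^k(\Ga):\ |f|<s_0\}$.
\item[(R)] We call $f$ admissible if $f\ge0$. We set $\Om_f:=\Om$, $\Ga_f:=\Ga$, and impose $\partial_\nu u+fu=0$ on $\Ga$. We put $\cF^k:=\{f\in\cC^k(\Ga):\ f>0\}$.
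\end{itemize}

For $2\le k\le\infty$, the set $\cF^k$ is open in $\cC^k(\Ga)$, so its residual subsets are dense. In case (D), every bounded $\cC^k$ domain is of the form $\Om_f$ for a suitable $\Om$, and $\cF^k$ parametrizes the nearby $\cC^k$ domains.

We denote by
$$\la_1(f,q)\le\la_2(f,q)\le\cdots$$
the eigenvalues of $-\Delta+q$ in $L^2(\Om_f)$, counted with multiplicity. Potentials are defined on all of $\R^d$, although only their restrictions to $\Om_f$ matter.

\subsection{Main results}

Each statement below holds in both cases (D) and (R). Given an integer $k\ge2$, set
$$p:=4d+12k+18,\qquad m:=50dp,\qquad \beta:=\frac1{200(d+1)}.$$
We begin with uniqueness.

\begin{theorem}\label{thm1}
There is a residual set of $f\in\cF^k$ with the following property. For all $q,\tq\in W^{m,\infty}(\R^d,\R)$, the condition
$$\la_n(f,q)-\la_n(f,\tq)=O(n^{-p}),\quad n\to\infty,$$
implies $q=\tq$ in $\Om_f$. In particular, $q=\tq$ in $\Om_f$ if $\la_n(f,q)=\la_n(f,\tq)$ for all large $n$.
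\end{theorem}

The residual set does not depend on the potentials. Thus a generic $\cC^k$ domain carries no pair of distinct Dirichlet isospectral smooth potentials. The potentials need not be small, generic, symmetric or analytic, nor agree near the boundary.

Stability will hold for almost every $f$, in a sense that we now describe. Fix $\chi\in\cC_0^\infty(B(0,1),[0,1])$ with $\chi=1$ on $B(0,1/2)$. For $h\in(0,1)$, let $\Sigma_h$ be a maximal subset of $\Ga$ whose points are at distance at least $3h$ from each other. Put
$$\chi_{h,\sigma}(x):=h^{k+1}\chi\Big(\frac{x-\sigma}h\Big),\quad x\in\Ga,\ \sigma\in\Sigma_h.$$
For fixed $h$, these bumps have disjoint supports and $\cC^k$ norms $O(h)$. Given $f_0\in\cF^k$, take $j_0$ so large that all the functions
\begin{equation}\label{series}
f=f_0+\sum_{j\ge j_0}\ \sum_{\sigma\in\Sigma_{2^{-j}}}X_{j,\sigma}\,\chi_{2^{-j},\sigma},\qquad X_{j,\sigma}\in\{0,1\},
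\end{equation}
belong to $\cF^k$. They satisfy $\|f-f_0\|_{\cC^k}=O(2^{-j_0})$. Finally, for $M\ge1$, let
$$Q_M:=\{q\in W^{m,\infty}(\R^d,\R):\ \|q\|_{W^{m,\infty}}\le M\}.$$

\begin{theorem}\label{thm2}
Let the $X_{j,\sigma}$ in \eqref{series} be independent and uniformly distributed. Then, almost surely, for each $M\ge1$ there is a constant $C=C(\Om,k,f,M)$ such that the following holds. If $q,\tq\in Q_M$ and $\delta\in(0,1)$ satisfy
\begin{equation}\label{close}
|\la_n(f,q)-\la_n(f,\tq)|\le\delta+Mn^{-p},\quad 1\le n\le\delta^{-1},
\end{equation}
then
\begin{equation}\label{stab}
\|q-\tq\|_{L^\infty(\Om_f)}\le C\delta^{\frac{\beta}{2p}}.
\end{equation}
\end{theorem}

Condition \eqref{close} involves only finitely many eigenvalues. Moreover, the min-max principle gives $|\la_n(f,q)-\la_n(f,\tq)|\le2M$. So we may discard the indices $n<n_0$ if we replace $M$ by $2Mn_0^p$, which proves the next statement.

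\begin{corollary}\label{cor1}
For a dense set of $f\in\cF^k$, and for all $M\ge1$ and $n_0\in\N$, there is $C>0$ such that
$$\|q-\tq\|_{L^\infty(\Om_f)}\le C\sup_{n\ge n_0}|\la_n(f,q)-\la_n(f,\tq)|^{\frac{\beta}{2p}},\quad q,\tq\in Q_M.$$
\end{corollary}

There is also a version for $\cC^\infty$ domains and coefficients. We call a set of potentials smoothly bounded if it is bounded in $W^{j,\infty}(\R^d,\R)$ for every $j$.

\begin{corollary}\label{cor2}
Let $\mathcal Q$ be a countable union of smoothly bounded sets. There is a residual set of $f\in\cF^\infty$ for which any $q,\tq\in\mathcal Q$ with $\la_n(f,q)=\la_n(f,\tq)$ for all large $n$ coincide in $\Om_f$.
\end{corollary}

For instance, $\mathcal Q$ may consist of all compactly supported Gevrey functions of all orders. After a cutoff, this includes every potential that is analytic near $\overline{\Om_f}$.

\subsection{Remarks on the assumptions}

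Some $f$ must be excluded. If an isometry $R$ preserves the domain and the boundary condition, then $q$ and $q\circ R$ are isospectral. The assumption $d\ge2$ is needed too, since the Dirichlet isospectral sets on an interval are infinite dimensional \cite{PT}. On the other hand, we assume no convexity and nothing about the billiard flow. In case (R) the domain may be a ball.

The proof requires the potentials to be smoother than $f$, and we have not optimized $m$, $p$ or $\beta$. It does not exhibit an explicit $f$, and it does not decide whether Corollary \ref{cor2} holds for the class of all smooth potentials.

\subsection{Selected bibliography}

Borg \cite{B} proved that two spectra determine a Sturm-Liouville potential, while in general one does not. For $d\ge2$, Nachman, Sylvester and Uhlmann \cite{NSU} and Novikov \cite{N} recovered $q$ from the eigenvalues together with the boundary traces of the normalized eigenfunctions. Isozaki \cite{I} showed that finitely many of these pairs can be dropped. Stability under asymptotic knowledge of the data followed in \cite{CS,KKS}, and the form of \eqref{close} is modeled on \cite{CS}. For the Robin problem, Choulli, Metidji and Soccorsi \cite{CMS} bounded $q-\tq$ by a power of the asymptotic distance between the eigenvalues, assuming that all but finitely many traces coincide. Metidji and Mokhtari \cite{MM} recently relaxed this to square summable trace differences, and also recovered the Robin coefficient. Unnormalized and sparse data on closed manifolds are treated in \cite{FK}. Several of these works allow far rougher potentials than ours, but all of them use infinitely many eigenfunctions.

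The result closest to ours is due to Kurylev, Lassas and Weder \cite{KLW}. They pointed out that a multidimensional analogue of Borg's problem should involve eigenvalues only. They recovered the operator from the spectra of an infinite dimensional family of Robin coefficients. Their theorem also yields an unknown metric, and their coefficients vary only on a part of the boundary. The recovery of a wave speed from a varying Robin parameter is studied in \cite{HKLO}. For the potential on a known domain, Theorems \ref{thm1} and \ref{thm2} reduce the family of spectra to a single one.

Earlier results for a single spectrum rely on special geometry. They concern, for example, closed negatively curved manifolds with simple length spectrum \cite{GK,CrS}, or classes of analytic potentials on tori and rectangles \cite{ERT,ER}. We refer to \cite{DH,Z} for surveys.

To handle the missing eigenvalues, we use a device of \cite{CMS}, which originates in \cite{I}. A series built from the spectral data is estimated term by term on the parabola $\la=(\tau+i)^2$. At high energy each individual mode is negligible compared with the first Born term, and that term is a linear transform of $q-\tq$. In \cite{CMS} the series is a boundary pairing of plane waves, and single modes are removed by a van der Corput inequality. Here the series is a mixed second difference, with respect to $f$, of the trace of a high power of the resolvent. The high power removes the single modes, and the Born term is the mean of $q-\tq$ along a chord.

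Other ingredients are borrowed as well. Varying the boundary condition in place of observing eigenfunctions is the idea of \cite{KLW}. Four-term relative traces are familiar in obstacle scattering \cite{HSW}, and our use of the Phragm\'en-Lindel\"of principle resembles \cite{CoS}. Encoding many measurements in one appears in \cite{HLO}. To pass from four spectra to one, we play a probability bound against metric entropy, as in embedding theorems such as \cite{HK}. Mandache \cite{M} used entropy in the opposite direction, to prove instability.

\subsection{Outline}

Section \ref{sec-pre} introduces the four-term trace and bounds it from above when the spectra are close. In Section \ref{sec-proof} we deduce the main results from this bound and a competing lower bound. The lower bound is a Born type inequality, proved in Section \ref{sec-born}. The appendices contain the choice of the chord and the heat kernel estimates.

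\section{Preliminaries}\label{sec-pre}

Fix $M\ge1$ and set
\begin{align*}
\cF_M&:=\{f\in\cF^2:\ \|f\|_{\cC^2}\le M\},\\
Q_M^+&:=\{q\in W^{1,\infty}(\R^d):\ q\ge0,\ \|q\|_{W^{1,\infty}}\le2M\}.
\end{align*}
Adding the constant $M$ maps $Q_M$ into $Q_M^+$ and does not affect \eqref{close}. When \eqref{close} holds, we say that $q$ and $\tq$ are $\delta$-close at $f$.

Fix a ball $B$ containing $\overline{\Om_f}$ for all admissible $f$, and put $L:=2\diam B+1$. Unless otherwise stated, the positive constants $c$, $C$, and the meaning of ``$h$ small'', depend only on $\Om$, $s_0$, $\chi$, $k$ and $M$.

\subsection{Perturbations and rectangles}

For $f\in\cF_M$, $h$ small and $X\in\{0,1\}^{\Sigma_h}$, put
$$f_X:=f+\sum_{\sigma\in\Sigma_h}X_\sigma\chi_{h,\sigma}.$$
Each $g=f_X$ is admissible, and $\|g-f\|_{\cC^k}\le Ch$. The domains $\Om_g$ are therefore uniformly $\cC^2$. In particular they satisfy a uniform interior ball condition, and the area of $\Ga_g$ is at most $C$. The signed distance $\sd_g$ to $\Ga_g$, taken positive in $\Om_g$, is $\cC^2$ on $\{|\sd_g|<c\}$ with Hessian bounded by $C$. We also have
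\begin{equation}\label{dist}
|\sd_g-\sd_f|\le Ch\ \text{ on }\R^d,\qquad|\nabla\sd_g-\nabla\sd_f|\le Ch\ \text{ on }\Ga_f.
\end{equation}
The min-max principle and Weyl's law on fixed domains give, for $q\in Q_M^+$,
\begin{equation}\label{weyl}
\la_n(g,q)\ge0,\qquad cn^{2/d}\le1+\la_n(g,q)\le Cn^{2/d}.
\end{equation}

Let $I,J\subset\Sigma_h$ be disjoint. Write $X=(u,v,w)$, where $u$, $v$, $w$ are the restrictions of $X$ to $I$, to $J$, and to the remaining points. A \emph{rectangle over $(I,J)$} consists of four vertices
$$(u,v,w),\quad(u',v,w),\quad(u,v',w),\quad(u',v',w),\qquad u\ne u',\ v\ne v'.$$
Given a rectangle and a quantity $\Psi$ that depends on the boundary function, we set
$$\Box\Psi:=\Psi(f_{(u,v,w)})-\Psi(f_{(u',v,w)})-\Psi(f_{(u,v',w)})+\Psi(f_{(u',v',w)}).$$

\subsection{A representation formula}

Consider the two traces
$$S(\la;g,q):=\sum_{n\ge1}(\la_n(g,q)-\la)^{-p},\qquad Z(t;g,q):=\sum_{n\ge1}e^{-t\la_n(g,q)}.$$
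For $q,\tq\in Q_M^+$ and a given rectangle, define
\begin{align*}
F(z)&:=\Box\big[S(z^2;\cdot,q)-S(z^2;\cdot,\tq)\big],\\
E(t)&:=\Box\big[Z(t;\cdot,q)-Z(t;\cdot,\tq)\big].
\end{align*}
By \eqref{weyl}, $F$ is holomorphic for $\operatorname{Im}z>0$, and
\begin{equation}\label{Ebound}
|E(t)|\le C(1+t^{-d/2}),\quad t>0.
\end{equation}
Integrating term by term, we obtain
\begin{equation}\label{rep}
F(i\kappa)=\frac1{(p-1)!}\int_0^\infty t^{p-1}e^{-\kappa^2t}E(t)\dd t,\quad\kappa>0.
\end{equation}

\subsection{An Isozaki type estimate}

\begin{lemma}\label{lem-up}
Let $q,\tq\in Q_M^+$ be $\delta$-close at $f_X$ for the four vertices $X$ of a rectangle. Assume that $E(t)=O(e^{-\ell_0^2/t})$ as $t\to0$ for some $\ell_0\in(0,L]$, with an arbitrary implied constant. Then
$$|F(i/h)|\le C(\delta+h^{2p})e^{-2\ell_0/h},$$
where $C$ does not depend on that implied constant.
\end{lemma}

\begin{proof}
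Let $z\in\Pi:=\{\operatorname{Im}z\ge1\}$ and $\la\ge0$. Then
$$|\la-z^2|=|\sqrt\la-z|\,|\sqrt\la+z|\ge(1+\la)^{1/2},$$
and hence $|z|^2\le|\la-z^2|+\la\le2(1+\la)^{1/2}|\la-z^2|$. If $\la$ lies between $\la_n(f_X,q)$ and $\la_n(f_X,\tq)$, these bounds and \eqref{weyl} give
$$|\la-z^2|^{-p-1}\le C\min\big(n^{-2},\,n^{p/2}|z|^{-2p}\big).$$
So the $n$-th term of $S(z^2;f_X,q)-S(z^2;f_X,\tq)$ has modulus at most
$$C\big(\delta n^{-2}+n^{-p/2}|z|^{-2p}\big)$$
if $n\le\delta^{-1}$. For $n>\delta^{-1}$ it is at most $Cn^{-2}$, because the eigenvalues differ by at most $2M$. Summing over $n$, we get
\begin{equation}\label{parabola}
|F(z)|\le C(\delta+|z|^{-2p}),\quad z\in\Pi.
\end{equation}
Next, split \eqref{rep} at $t=1$ and use $\kappa^2t+\ell_0^2/t\ge2\ell_0\kappa$. This shows that $F(i\kappa)=O(e^{-2\ell_0\kappa})$ as $\kappa\to\infty$.

Now consider
$$H(z):=e^{-2i\ell_0z}\Big(\frac{2z}{z+i/h}\Big)^{2p}F(z).$$
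On $\Pi$, the middle factor has modulus at most $4^p\min(1,h|z|)^{2p}$. By \eqref{parabola}, $H$ is of exponential type in $\Pi$ and
$$|H(\tau+i)|\le C(\delta+h^{2p}),\quad\tau\in\R.$$
It is also bounded on $i[1,\infty)$. The Phragm\'en-Lindel\"of principle in the two quadrants of $\Pi$ shows that $H$ is bounded. The same principle in $\Pi$ then gives $|H(i/h)|\le C(\delta+h^{2p})$. Since $H(i/h)=e^{2\ell_0/h}F(i/h)$, the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}, and Corollary \ref{cor2}}\label{sec-proof}

\subsection{Stability at one scale}

Let $\cO_{h,M}$ be the set of admissible $g$ such that all $q,\tq\in Q_M$ that are $h^{2p}$-close at $g$ satisfy
$$\|q-\tq\|_{L^\infty(\Om_g)}<h^\beta.$$
This set shrinks as $M$ grows.

It is relatively open for the $\cC^2$ topology. Indeed, $Q_M$ is compact for locally uniform convergence, and $\|q-\tq\|_{L^\infty(\Om_g)}$ is continuous in $(g,q,\tq)$. Each $\la_n(g,q)$ is continuous too, by the min-max principle, combined with a change of variables in case (D) and with the trace inequality in case (R). So the complement of $\cO_{h,M}$ is closed.

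\begin{proposition}\label{prop-scale}
Let $f\in\cF_M$, let $h$ be small, and let $X$ be uniformly distributed in $\{0,1\}^{\Sigma_h}$. Then $\mathbb P(f_X\notin\cO_{h,M})\le h$.
\end{proposition}

\begin{proof}
We first treat one pair of potentials, and then all pairs at once.

\smallskip
\noindent{\it Step 1.} Fix $q,\tq\in Q_M^+$ with $\|q-\tq\|_{L^\infty(\Om_f)}\ge h^\beta/2$. Let $\mathcal E$ be the set of $X$ such that $q$ and $\tq$ are $3h^{2p}$-close at $f_X$. Let $I$, $J$ be the sets of $N=\lfloor h^{-1/20}\rfloor$ points given by Proposition \ref{prop-born} below. We claim that $\mathcal E$ contains no rectangle over $(I,J)$.

Suppose that it contains one, and let $\ell$ be as in Proposition \ref{prop-born}. By \eqref{born1} and Lemma \ref{lem-up},
\begin{equation}\label{upper}
e^{2\ell/h}|F(i/h)|\le Ch^{2p}.
\end{equation}
For a lower bound, insert \eqref{born2} into \eqref{rep} with $\kappa=1/h$. The positive term contributes at least $c(\ell h)^{p-1}h^{p/2}e^{-2\ell/h}$. The negative term is controlled by
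$$\frac t{h^2}+\frac{\ell^2+\sqrt h}t\ge\frac{2\ell}h+\frac1{L\sqrt h},\quad0<t\le Lh.$$
By \eqref{Ebound}, the range $t>Lh$ contributes at most $Ce^{-L/h}\le Ce^{-(2\ell+1)/h}$ in modulus. As $\ell\ge h^{1/100}$, we find
$$e^{2\ell/h}|F(i/h)|\ge ch^{1.51p}-Ce^{-1/(L\sqrt h)}.$$
This contradicts \eqref{upper} for small $h$.

\smallskip
\noindent{\it Step 2.} We now count, following K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. Fix $w$, and let $r_u$ be the number of $v$ with $(u,v,w)\in\mathcal E$. By Step 1, a pair $v\ne v'$ occurs for at most one $u$. Hence $\sum_ur_u(r_u-1)\le2^{2N}$, and the Cauchy-Schwarz inequality gives $\sum_ur_u\le2^N+2^{3N/2}$. Therefore
\begin{equation}\label{prob}
\mathbb P(X\in\mathcal E)\le2^{1-N/2}.
\end{equation}
After adding a constant, the same bound applies to pairs in $Q_M$.

\smallskip
\noindent{\it Step 3.} Put $\delta=h^{2p}$. Cover $B$ by cubes of side $c\delta^{1/m}$. At their centers, round the derivatives of $q\in Q_M$ of order less than $m$ to multiples of $c\delta$. By Taylor's formula, two potentials with the same rounded values differ by at most $\delta$ on $B$. So $Q_M$ contains a $\delta$-net $\mathcal N$ for the norm of $L^\infty(B)$ with
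$$\log\#\mathcal N\le C\delta^{-d/m}\log(1/\delta)\le Ch^{-1/25}\log(1/h).$$
If $f_X\notin\cO_{h,M}$, replace an offending pair by nearest points $q,\tq\in\mathcal N$. These are $3\delta$-close at $f_X$. Since $\Om_{f_X}\subset\Om_f$, they satisfy $\|q-\tq\|_{L^\infty(\Om_f)}\ge h^\beta-2\delta\ge h^\beta/2$. Thus \eqref{prob} yields
$$\mathbb P(f_X\notin\cO_{h,M})\le(\#\mathcal N)^2\,2^{1-N/2},$$
which is at most $h$ for small $h$, because $1/25<1/20$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

For $M,j\in\N$, the set
$$\mathcal U_{M,j}:=\cF^k\cap\bigcup_{h<1/j}\cO_{h,M}$$
is open in $\cF^k$. It is also dense. Indeed, any $f\in\cF^k$ lies in $\cF_{M'}$ for some $M'\ge M$. For each small $h$, Proposition \ref{prop-scale} provides $f_X\in\cO_{h,M'}\subset\cO_{h,M}$, and $\|f_X-f\|_{\cC^k}\le Ch$.

Let $f$ belong to all the $\mathcal U_{M,j}$, and let $q$, $\tq$ be as in the theorem. For $M$ large, they lie in $Q_M$ and satisfy \eqref{close} for every $\delta$. Hence $\|q-\tq\|_{L^\infty(\Om_f)}<h^\beta$ for arbitrarily small $h$. \qed

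\subsection{Proof of Theorem \ref{thm2}}

It suffices to treat each integer $M$ so large that all the functions \eqref{series} lie in $\cF_M$. For large $j$, condition on the variables $X_{j',\sigma}$ with $j'\ne j$. Proposition \ref{prop-scale} gives $\mathbb P(f\notin\cO_{2^{-j},M})\le2^{-j}$. By the Borel-Cantelli lemma, there is almost surely a $j_1$ such that $f\in\cO_{2^{-j},M}$ for all $j\ge j_1$.

Assume \eqref{close}, and define $j\ge0$ by $2^{-2p(j+1)}<\delta\le2^{-2pj}$. Then $q$ and $\tq$ are $2^{-2pj}$-close at $f$. If $j\ge j_1$, we obtain
$$\|q-\tq\|_{L^\infty(\Om_f)}<2^{-j\beta}\le2\delta^{\frac\beta{2p}}.$$
Otherwise $\delta>2^{-2pj_1}$, and \eqref{stab} follows from $\|q-\tq\|_{L^\infty}\le2M$. \qed

\subsection{Proof of Corollary \ref{cor2}}

Write $\mathcal Q$ as an increasing union of smoothly bounded sets $\mathcal Q_l$, $l\in\N$. We now let $k$ vary, and write $p_k$, $Q^k_M$ and $\cO^k_{h,M}$. Choose $M_{k,l}\ge2l^{p_k}\sup_{q\in\mathcal Q_l}\|q\|_{L^\infty}$ such that $\mathcal Q_l\subset Q^k_{M_{k,l}}$. The sets
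$$\cF^\infty\cap\bigcup_{k\ge2}\ \bigcup_{h<1/j}\cO^k_{h,M_{k,l}},\quad j,l\in\N,$$
are open in $\cF^\infty$. They are dense by the argument used for Theorem \ref{thm1}, because the bumps are smooth and every $\cC^\infty$ neighborhood contains the smooth elements of a $\cC^k$ ball.

Let $f$ belong to all these sets, and let the eigenvalues of $q,\tq\in\mathcal Q$ agree for $n\ge n_0$. Take $l\ge n_0$ with $q,\tq\in\mathcal Q_l$. Then \eqref{close} holds with $p=p_k$ and $M=M_{k,l}$, for all $k$ and $\delta$. As $\beta$ does not depend on $k$, we conclude that $q=\tq$ in $\Om_f$. \qed

\section{A Born type inequality}\label{sec-born}

This section supplies the lower bound used in Step 1 above.

\subsection{Notations and statement}

Throughout, $h$ is small and
$$\eta:=h^{1/100},\qquad\zeta:=h^{2/5},\qquad N:=\lfloor h^{-1/20}\rfloor.$$
We write $\varrho:=\tq-q$ and
$$\langle\varrho\rangle_{x,y}:=\int_0^1\varrho(x+s(y-x))\dd s.$$
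The free heat kernel is $G(t,x,y):=(4\pi t)^{-d/2}e^{-|x-y|^2/(4t)}$, and $K_D$ is the Dirichlet heat kernel of an open set $D$.

\begin{proposition}\label{prop-born}
Let $f\in\cF_M$, and let $q,\tq\in Q_M^+$ satisfy $\|\varrho\|_{L^\infty(\Om_f)}\ge h^\beta/2$. There are disjoint sets $I,J\subset\Sigma_h$, of $N$ points each, with the following property. For every rectangle over $(I,J)$ there is $\ell\in[\eta,\diam B]$ such that, with $h$ fixed,
\begin{equation}\label{born1}
E(t)=O\big(e^{-(\ell-Ch)^2/t}\big),\quad t\to0,
\end{equation}
and, for one choice of the sign and with $T:=[\ell h,\ell h+h^2]$,
\begin{equation}\label{born2}
\pm E(t)\ge h^{p/2-2}e^{-\ell/h}\mathbf 1_T(t)-e^{-(\ell^2+\sqrt h)/t},\quad0<t\le Lh.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop-born}}

\subsubsection{Choice of $I$ and $J$}

Since $h^{\beta(d+1)}=\sqrt\eta$, Lemma \ref{lem-chord} applies. It provides a chord $[x_0,y_0]$ of $\Om_f$, with direction $\theta$. Exchanging $q$ and $\tq$ if necessary, we have $\langle\varrho\rangle_{x_0,y_0}\ge\eta$.

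Let $\theta^\top$ be the component of $\theta$ tangent to $\Ga_f$. By Lemma \ref{lem-chord}(iii), $|\theta^\top|\ge\eta/2$ within distance $h^{1/4}$ of $x_0$ or $y_0$. Follow the field $-\theta^\top/|\theta^\top|^2$ from $x_0$, and the opposite field from $y_0$, for the time $Nh^{1/3}$. Along these two curves $\theta\cdot x$ varies at unit rate. Their lengths are at most $2Nh^{1/3}/\eta\le h^{1/4}/2$.

Identify $\Sigma_h$ with a subset of $\Ga_f$, using $\sigma\mapsto\sigma-f(\sigma)\nu(\sigma)$ in case (D). Every point of $\Ga_f$ is within $Ch$ of this subset. So we can pick points $x_i$, $y_j$ in it, $1\le i,j\le N$, with
\begin{gather*}
|x_i-x_0|\le h^{1/4},\qquad\theta\cdot(x_i-x_0)=-ih^{1/3}+O(h),\\
|y_j-y_0|\le h^{1/4},\qquad\theta\cdot(y_j-y_0)=jh^{1/3}+O(h).
\end{gather*}
These $2N$ points are distinct. We take $I=\{x_1,\dots,x_N\}$ and $J=\{y_1,\dots,y_N\}$. Since $|x_0-y_0|\ge2\eta$, Pythagoras' theorem gives
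\begin{equation}\label{lengths}
|x_i-y_j|=|x_0-y_0|+(i+j)h^{1/3}+O(h^{1/2}/\eta).
\end{equation}

Fix a rectangle over $(I,J)$. Call $(x_i,y_j)$ an \emph{active pair} if $u_i\ne u_i'$ and $v_j\ne v_j'$. Let $(x_*,y_*)$ be the active pair with the smallest $i$ and the smallest $j$, and put $\ell:=|x_*-y_*|$. By \eqref{lengths}, $\ell\ge2\eta$ and
\begin{equation}\label{gap}
|x_i-y_j|\ge\ell+\tfrac12h^{1/3}\quad\text{for every other active pair.}
\end{equation}
Exchanging $u$ with $u'$, or $v$ with $v'$, only changes the sign of $E$. We may thus assume that $u$ vanishes at $x_*$ and that $v$ vanishes at $y_*$. Put
$$g:=f_{(u,v,w)},\qquad a:=f_{(u',v,w)}-g,\qquad b:=f_{(u,v',w)}-g.$$
The four vertices then correspond to $g$, $g+a$, $g+b$ and $g+a+b$.

In each of the cases (D) and (R), we will prove \eqref{born1} and
\begin{equation}\label{goal}
E(t)\ge ch^{2d+6k+6}e^{-\ell/h}\mathbf 1_T(t)-Ct^{-3d}e^{-(\ell^2+\zeta/2)/t},\quad0<t\le Lh.
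\end{equation}

\subsubsection{Heat flow along the chord}

Let $0<s\le Lh$. Let $x,y\in\Om_g$ satisfy $|x-x_*|,|y-y_*|\le\sqrt h$ and $\sd_g(x),\sd_g(y)\le\sqrt s$. We claim that
\begin{equation}\label{tube}
K_{\Om_g}(s,x,y)\ge c\,\sd_g(x)\sd_g(y)\,e^{-|x-y|^2/(4s)}.
\end{equation}

Move $x$ and $y$ along $\nabla\sd_g$ to the points $\hat x$ and $\hat y$ at which $\sd_g=\sqrt s$. By Lemma \ref{lem-tube}, it suffices to check that $\sd_g\ge\sqrt s$ on $[\hat x,\hat y]$. The endpoints of this segment are within $2h^{1/4}$ of $x_0$ and $y_0$, so its direction $\hat\theta$ satisfies $|\hat\theta-\theta|\le Ch^{1/4}/\eta$.

Lemma \ref{lem-chord}(ii) implies $\theta\cdot\nabla\sd_f(x_0)\ge\eta$. By \eqref{dist}, within distance $\eta^2$ of $\hat x$ we therefore have
$$\hat\theta\cdot\nabla\sd_g\ge\eta-C\eta^2-Ch^{1/4}/\eta>0.$$
So $\sd_g\ge\sqrt s$ on that part of the segment, and likewise within distance $\eta^2$ of $\hat y$. Any other point of the segment is within $2h^{1/4}$ of a point of $[x_0,y_0]$ whose distance to both ends is at least $\eta^2/2$. There, Lemma \ref{lem-chord}(ii) and \eqref{dist} give $\sd_g\ge\eta^3/2-Ch^{1/4}\ge\sqrt s$. This proves \eqref{tube}.

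\subsubsection{The Dirichlet case}

\noindent(a) {\it Brownian loops.} Let $\mathsf b$ be the standard Brownian bridge in $\R^d$ on $[0,1]$. Let $\LL_t$ be the image of $(4\pi t)^{-d/2}\mathbf 1_B(x)\dd x\otimes\mathbb P$ under $(x,\mathsf b)\mapsto\omega:=x+\sqrt{2t}\,\mathsf b$. The Feynman-Kac formula for the Dirichlet heat trace \cite{S} gives
\begin{equation}\label{FK}
E(t)=\int W(\omega)\Big(e^{-t\int_0^1q(\omega)}-e^{-t\int_0^1\tq(\omega)}\Big)\dd\LL_t(\omega),
\end{equation}
where
$$W:=\mathbf 1_{\{\omega\subset\Om_g\}}-\mathbf 1_{\{\omega\subset\Om_{g+a}\}}-\mathbf 1_{\{\omega\subset\Om_{g+b}\}}+\mathbf 1_{\{\omega\subset\Om_{g+a+b}\}}.$$

Fix $r_1$ with $\mathbb P(\|\mathsf b\|_\infty\le r_1)\ge1/2$. We use Borell's Gaussian isoperimetric inequality \cite{Bo} in the following form. With probability at least $1-e^{-R^2/2}$, the path $\mathsf b$ is within uniform distance $r_1$ of a path in $H^1_0(0,1)$ whose derivative has $L^2$ norm at most $R$.

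Let $\cT(\Lambda)$ be the set of loops within uniform distance $r_1\sqrt{2t}$ of a closed curve $\gamma\in H^1(0,1)$ with $\|\gamma'\|_{L^2}\le2\Lambda$. Such a curve has length at most $2\Lambda$. Taking $R^2=2\Lambda^2/t$, we obtain
\begin{equation}\label{borell}
\LL_t(\cT(\Lambda)^c)\le Ct^{-d/2}e^{-\Lambda^2/t},\qquad\diam\omega\le\Lambda+C\sqrt t\ \text{ on }\cT(\Lambda).
\end{equation}

\smallskip
\noindent(b) {\it Loops that contribute.} The bump at $\sigma\in\Sigma_h$ removes from $\Om_f$ the dent $U_\sigma:=\Om_f\setminus\Om_{f+\chi_{h,\sigma}}$, which lies within $Ch$ of the corresponding point of $\Ga_f$. We have $\Om_{f_X}=\Om_f\setminus\bigcup_{X_\sigma=1}U_\sigma$. Hence the four terms of $W(\omega)$ cancel in pairs, unless $\omega$ meets both dents of some active pair.

In particular, $W(\omega)\ne0$ implies $\diam\omega\ge\ell-Ch$. Apply \eqref{borell} with $\Lambda=\ell-2Ch$ and $t\to0$. This gives \eqref{born1}, after enlarging $C$ to absorb the power of $t$.

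From now on $t\le Lh$ and $\cT:=\cT(\sqrt{\ell^2+\zeta})$. A loop in $\cT$ has diameter at most
$$\ell+\zeta/\eta+C\sqrt h\le\ell+\tfrac14h^{1/3}.$$
By \eqref{gap}, it cannot meet both dents of an active pair other than $(x_*,y_*)$. A loop that meets the dents at $x_*$ and $y_*$ lies in none of $\Om_{g+a}$, $\Om_{g+b}$, $\Om_{g+a+b}$. Therefore $W=\mathbf 1_{\mathcal A}$ on $\cT$, where $\mathcal A$ is the set of loops in $\Om_g$ that meet these two dents.

\smallskip
\noindent(c) {\it The Born term.} Let $\omega\in\mathcal A\cap\cT$. The associated curve $\gamma$, viewed on $\R/\mathbb Z$, passes through points $x'$, $y'$ within $C\sqrt h$ of $x_*$, $y_*$. Let $\gamma_0$ agree with $\gamma$ at these two instants and be affine in between. Then $\gamma_0'$ is orthogonal to $(\gamma-\gamma_0)'$ in $L^2$, and $\|\gamma_0'\|_{L^2}\ge2|x'-y'|$. Thus
$$\|\gamma-\gamma_0\|_\infty^2\le\|\gamma'\|_{L^2}^2-\|\gamma_0'\|_{L^2}^2\le4(\ell^2+\zeta)-4|x'-y'|^2\le C\zeta.$$
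Since $\int_0^1\varrho(\gamma_0)=\langle\varrho\rangle_{x',y'}$ and $\varrho$ is Lipschitz,
$$\int_0^1\varrho(\omega)\ge\langle\varrho\rangle_{x_0,y_0}-Ch^{1/5}\ge\eta/2.$$
So the parenthesis in \eqref{FK} is at least $\eta t/4$ on $\mathcal A\cap\cT$. It has modulus at most $1$ everywhere, and \eqref{borell} yields
\begin{equation}\label{ED}
E(t)\ge\tfrac14\eta t\,\LL_t(\mathcal A)-Ct^{-d/2}e^{-(\ell^2+\zeta)/t}.
\end{equation}

\smallskip
\noindent(d) {\it The mass of $\mathcal A$.} Let $t\in T$, and let $\sigma_*\in\Sigma_h$ correspond to $x_*$. The dent at $x_*$ contains
$$U:=\{\sigma-(f(\sigma)+s)\nu(\sigma):\ \sigma\in\Ga,\ |\sigma-\sigma_*|<h/2,\ \tfrac12h^{k+1}<s<h^{k+1}\}.$$
This set has volume at least $ch^{d+k}$. Since $g=f$ near $\sigma_*$, we have $ch^{k+1}\le\sd_g\le h^{k+1}$ on $U$. Define $V$ in the same way at $y_*$. Keep only the loops with $\omega(0)\in U$ and $\omega(1/2)\in V$. By the Markov property and \eqref{tube},
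$$\LL_t(\mathcal A)\ge\int_U\int_VK_{\Om_g}(t/2,x,y)^2\dd y\dd x\ge ch^{2d+6k+4}e^{-(\ell+Ch)^2/t}.$$
For $t\in T$ we have $(\ell+Ch)^2/t\le\ell/h+C$ and $\eta t\ge h^2$. Hence \eqref{ED} implies \eqref{goal}.

\subsubsection{The Robin case}

We use the Robin heat kernels $P_{g,q}$ of Appendix \ref{app-robin}.

\smallskip
\noindent(a) {\it A formula for $E$.} Integrating \eqref{duhamel} over the diagonal and passing to the limit, we get
$$\frac{\mathrm d}{\mathrm d\alpha}Z(t;g+\alpha a,q)=-t\int_\Ga a(x)P_{g+\alpha a,q}(t,x,x)\dd S(x),$$
and likewise with $g+b$ in place of $g$. Subtract the two identities, apply \eqref{duhamel} again, and integrate in $\alpha$. This gives
\begin{equation}\label{ER}
E(t)=t\int_0^1\!\int_0^t\!\int_\Ga\!\int_\Ga a(x)b(y)\,(Y_q-Y_{\tq})\dd S(x)\dd S(y)\dd s\dd\alpha,
\end{equation}
where
$$Y_q:=P_{g_1,q}(s,x,y)\,P_{g_2,q}(t-s,x,y),\qquad g_1:=g+\alpha a,\quad g_2:=g_1+b.$$
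Both $g_1$ and $g_2$ take values in $[0,M+1]$.

\smallskip
\noindent(b) {\it Upper bounds.} Let $0<s<t\le Lh$, and write $G_t(s):=G((1+t)s,x,y)$. Where $a(x)b(y)\ne0$, we have $|x-y|\ge\ell-2h\ge\eta$. Put
$$\mu:=\frac1s+\frac1{t-s}\ge\frac4t,\qquad A:=\frac{|x-y|^2}{4(1+t)}.$$
The function $\mu^{d/2}e^{-A\mu}$ decreases for $\mu\ge d/(2A)$, and $4/t\ge d/(2A)$. Hence
\begin{equation}\label{GG}
G_t(s)G_t(t-s)\le Ct^{-d/2}\mu^{d/2}e^{-A\mu}\le Ct^{-d}e^{-|x-y|^2/t}.
\end{equation}
By \eqref{gauss} with $\vartheta=t$, both $Y_q$ and $Y_{\tq}$ are at most $Ct^{-2d}e^{-|x-y|^2/t}$. This proves \eqref{born1}. Together with \eqref{gap}, it also shows that the active pairs other than $(x_*,y_*)$ contribute at most $Ct^{-2d}e^{-(\ell^2+\zeta)/t}$ to \eqref{ER} in modulus.

It remains to consider $x\in B(x_*,h)$ and $y\in B(y_*,h)$. There $a(x)\ge0$ and $b(y)\ge0$.

\smallskip
\noindent(c) {\it The Born term.} For $j=1,2$, formula \eqref{duhamel} gives
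$$(P_{g_j,q}-P_{g_j,\tq})(s,x,y)=\int_0^s\!\int_\Om P_{g_j,q}(r,x,\xi)\varrho(\xi)P_{g_j,\tq}(s-r,\xi,y)\dd\xi\dd r.$$
Replace both kernels on the right by $P_{g_j,0}$. By \eqref{dom} and the semigroup law, the error is at most $Cs^2P_{g_j,0}(s,x,y)$.

Next replace $\varrho(\xi)$ by $\varrho(\xi_r)$, where $\xi_r:=x+\frac rs(y-x)$. The integral becomes $s\langle\varrho\rangle_{x,y}P_{g_j,0}(s,x,y)$. The error coming from $|\xi-\xi_r|\le2\sqrt\zeta$ is at most $C\sqrt\zeta\,sP_{g_j,0}(s,x,y)$. For the other $\xi$, we use \eqref{gauss} and the product rule for Gaussians:
$$P_{g_j,0}(r,x,\xi)P_{g_j,0}(s-r,\xi,y)\le Ct^{-d}G_t(s)\,G\Big((1+t)\frac{r(s-r)}s,\xi,\xi_r\Big).$$
The time in the last factor is at most $t/2$. So the integral of that factor over $|\xi-\xi_r|>2\sqrt\zeta$ is at most $Ce^{-\zeta/t}$. Since $\langle\varrho\rangle_{x,y}\ge\eta-Ch^{1/4}$, we conclude that
$$(P_{g_j,q}-P_{g_j,\tq})(s,x,y)\ge\tfrac12\eta s\,P_{g_j,0}(s,x,y)-Ct^{-d}e^{-\zeta/t}G_t(s).$$
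Apply this to both terms of
$$Y_q-Y_{\tq}=(P_{g_1,q}-P_{g_1,\tq})(s)\,P_{g_2,q}(t-s)+P_{g_1,\tq}(s)\,(P_{g_2,q}-P_{g_2,\tq})(t-s).$$
Using \eqref{dom}, \eqref{gauss}, \eqref{GG} and $|x-y|^2\ge\ell^2-Ch$, we obtain
\begin{equation}\label{YR}
Y_q-Y_{\tq}\ge\tfrac14\eta t\,Y_0-Ct^{-3d}e^{-(\ell^2+\zeta/2)/t}.
\end{equation}

\smallskip
\noindent(d) {\it A lower bound for $Y_0$.} Let $t\in T$ and $s\in[t/2,t/2+h^2]$. Let $s'$ be $s$ or $t-s$, so that $s'\ge\ell h/2-h^2$. Let $U$ and $V$ be the balls of radius $h$ centered at $x_*-2h\nu(x_*)$ and $y_*-2h\nu(y_*)$. The semigroup law and \eqref{dom} give
$$P_{g_j,0}(s',x,y)\ge\int_U\!\int_VP_{g_j,0}(h^2,x,\xi)K_\Om(s'-2h^2,\xi,\xi')P_{g_j,0}(h^2,\xi',y)\dd\xi'\dd\xi.$$
By \eqref{near} and \eqref{tube}, the right hand side is at least
$$ch^2\exp\Big(-\frac{(\ell+6h)^2}{2\ell h-12h^2}\Big)\ge ch^2e^{-\ell/(2h)}.$$
Thus $Y_0\ge ch^4e^{-\ell/h}$ for these $s$, while $Y_0\ge0$ always. Each bump has integral at least $ch^{d+k}$ over $\Ga$. So for $t\in T$, the first term of \eqref{YR} contributes to \eqref{ER} at least
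$$c\,\eta t^2\,h^2\,h^{2d+2k}\,h^4e^{-\ell/h}\ge ch^{2d+2k+9}e^{-\ell/h}.$$
As $2k+9\le6k+6$, this proves \eqref{goal}.

\subsubsection{End of the proof}

We have $p/2-2=2d+6k+7$, so for small $h$ the first term of \eqref{goal} dominates the first term of \eqref{born2}. For $t\le Lh$ we also have $(\zeta/2-\sqrt h)/t\ge ct^{-3/5}$, and hence $Ct^{-3d}e^{-(\zeta/2-\sqrt h)/t}\le1$. Therefore \eqref{goal} implies \eqref{born2}. \qed

\appendix

\section{A chord that detects the potential}

\begin{lemma}\label{lem-chord}
There is $c_0>0$ with the following property. Let $f\in\cF_M$, let $\varrho$ be real valued with $\|\varrho\|_{W^{1,\infty}(\R^d)}\le4M$, and let $0<\eta\le c_0\|\varrho\|_{L^\infty(\Om_f)}^{d+1}$. Then there are $x_0,y_0\in\Ga_f$ such that:
\begin{itemize}
\item[(i)] $|x_0-y_0|\ge2\eta$ and $|\langle\varrho\rangle_{x_0,y_0}|\ge\eta$;
\item[(ii)] $\sd_f(x)\ge\eta\min(1,|x-x_0|,|x-y_0|)$ for all $x\in[x_0,y_0]$;
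\item[(iii)] the vector $\theta:=(y_0-x_0)/|y_0-x_0|$ satisfies $|\theta^\top|\ge\eta$ at $x_0$ and at $y_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\mu:=\|\varrho\|_{L^\infty(\Om_f)}$ and $\varrho_0:=\varrho\mathbf 1_{\Om_f}$. Parametrize lines as $y+\R\theta$, with $\theta\in\mathbb S^{d-1}$ and $y\in\theta^\perp$, and give them the measure $\mathrm dy\dd\theta$. Let $\mathcal X(\theta,y)$ be the integral of $\varrho_0$ along the line.

By the interior ball condition, $\Om_f$ contains a ball $B(\bar x,r)$ with $r=c\mu$ on which $|\varrho|\ge\mu/2$. So $\varphi:=\chi((\cdot-\bar x)/r)$ satisfies $|\int\varrho_0\varphi|\ge c\mu^{d+1}$. Parseval's identity and polar coordinates give
$$c\mu^{d+1}\le\int_{\mathbb S^{d-1}}\int_{\theta^\perp}|\hat\varrho_0(\xi)|\,|\hat\varphi(\xi)|\,|\xi|\dd\xi\dd\theta.$$
For $\xi\in\theta^\perp$ we have $|\hat\varrho_0(\xi)|\le\|\mathcal X(\theta,\cdot)\|_{L^1}$. By scaling, $\int_{\theta^\perp}|\hat\varphi(\xi)||\xi|\dd\xi\le C$. Hence
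\begin{equation}\label{xray}
\|\mathcal X\|_{L^1}\ge c\mu^{d+1}.
\end{equation}

We discard two families of lines. The first consists of the lines that meet $\Ga_f$ at a point where $|\theta^\top|<\eta$. Projection onto $\theta^\perp$ does not increase area, so by Fubini's theorem this family has measure at most $C\eta^{d-1}$.

The second consists of the lines through a point where $|\sd_f|<\eta$ and $|\theta\cdot\nabla\sd_f|<\eta$. Such a line contains a segment of length $\eta$ on which $|\sd_f|<2\eta$ and $|\theta\cdot\nabla\sd_f|<C\eta$. These two conditions define a subset of $\R^d\times\mathbb S^{d-1}$ of measure at most $C\eta^2$. So the second family has measure at most $C\eta$.

The function $\mathcal X$ is bounded by $C$, and its support has measure at most $C$. If $c_0$ is small, \eqref{xray} shows that $|\mathcal X|\ge c\mu^{d+1}$ on some remaining line. This line meets $\Om_f$ in open segments of total length at most $\diam B$. One of them, say $(x_0,y_0)$, satisfies $|\langle\varrho\rangle_{x_0,y_0}|\ge c\mu^{d+1}\ge\eta$. Property (iii) holds by construction.

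Along this segment $\sd_f$ is positive and $1$-Lipschitz, and it vanishes at both ends. Wherever $\sd_f<\eta$, its derivative has modulus at least $\eta$. So it has no interior local extremum below $\eta$. It follows that $|x_0-y_0|\ge2\eta$, and that $\{\sd_f<\eta\}$ consists of two intervals adjacent to the ends. This gives (ii).
\end{proof}

\section{Heat kernel estimates}

\subsection{The Dirichlet kernel in a tube}

\begin{lemma}\label{lem-tube}
Let $s>0$, and let the open set $D$ contain $B(\xi,\sqrt s)$ for all $\xi\in[\hat x,\hat y]$. Then, for $x\in B(\hat x,\sqrt s)$ and $y\in B(\hat y,\sqrt s)$,
$$K_D(s,x,y)\ge c_d\Big(1-\frac{|x-\hat x|}{\sqrt s}\Big)\Big(1-\frac{|y-\hat y|}{\sqrt s}\Big)G(s,x,y),$$
where $c_d>0$ depends only on $d$.
\end{lemma}

\begin{proof}
The ratio $K_D/G$ is the probability that the Brownian bridge from $x$ to $y$ stays in $D$. Subtracting the uniform motion from $\hat x$ to $\hat y$ turns it into the bridge from $x-\hat x$ to $y-\hat y$. If the second bridge stays in $B(0,\sqrt s)$, then the first stays in $D$. By scaling, the claim reduces to the classical bound
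$$K_{B(0,1)}(1,\xi,\xi')\ge c_d(1-|\xi|)(1-|\xi'|),$$
for which see \cite[Chapter 4]{D}.
\end{proof}

\subsection{The Robin kernel}\label{app-robin}

Let $g\in\cC^2(\Ga)$ take values in $[0,M+1]$, and let $q\in Q_M^+$. Denote by $P_{g,q}$ the heat kernel of $-\Delta+q$ on $\Om$ with the condition $\partial_\nu u+gu=0$. It is symmetric and continuous on $(0,\infty)\times\overline\Om\times\overline\Om$. Domination of semigroups \cite[Chapters 2 and 4]{O} gives
\begin{equation}\label{dom}
e^{-2Mt}P_{g,0}\le P_{g,q}\le P_{g,0},\qquad K_\Om\le P_{g,0}\le P_{0,0}.
\end{equation}
Duhamel's formula reads
\begin{equation}\label{duhamel}
(P_{g,q}-P_{g',q'})(t,x,y)=\int_0^t\!\int_{\overline\Om}P_{g,q}(s,x,\xi)P_{g',q'}(t-s,\xi,y)\dd\mathfrak m(\xi)\dd s,
\end{equation}
where $\mathrm d\mathfrak m=(q'-q)\dd\xi+(g'-g)\dd S$ and $\mathrm dS$ is the surface measure on $\Ga$.

We use two known bounds for the Neumann kernel of a smooth bounded domain. For $0<t\le1$,
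\begin{align*}
P_{0,0}(t,x,y)&\le Ct^{-d/2}\Big(1+\frac{|x-y|^2}{4t}\Big)^{d/2}e^{-|x-y|^2/(4t)},\\
P_{0,0}(t,x,y)&\ge ct^{-d/2}\quad\text{if }|x-y|\le4\sqrt t.
\end{align*}
The first is \cite[Theorem 4.1]{CoS}, applied to $1-\Delta$ with the Neumann condition. This operator satisfies the two hypotheses of that theorem, namely the Davies-Gaffney estimate and the diagonal bound $Ct^{-d/2}$. The second is a special case of the Gaussian lower bound in \cite{CK,GS}.

The first bound and \eqref{dom} imply
\begin{equation}\label{gauss}
P_{g,q}(s,x,y)\le C\vartheta^{-d/2}G((1+\vartheta)s,x,y),\quad s,\vartheta\in(0,1].
\end{equation}
In particular $\int_\Ga P_{0,0}(s,x,\xi)\dd S(\xi)\le Cs^{-1/2}$. Splitting the time integral in \eqref{duhamel} at $t/2$, we get $P_{0,0}-P_{g,0}\le Ct^{(1-d)/2}$. Combined with the second bound, this gives, for small $h$,
\begin{equation}\label{near}
P_{g,0}(h^2,x,y)\ge ch^{-d},\quad x,y\in\overline\Om,\ |x-y|\le4h.
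\end{equation}

\end{document}
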